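\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\title{Monodromy of subvarieties of Hilbert modular varieties}
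\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the question of Griffiths and Schmid on the arithmeticity of monodromy groups, for degenerating families of abelian varieties with real multiplication. Let \(Y\) be a Hilbert modular variety attached to a totally real field \(F\). We prove that the fundamental group of a non-complete subvariety maps onto a finite index subgroup of \(\pi_{1}(Y)\) as soon as the dimension of the subvariety exceeds the degree of every proper subfield of \(F\). The bound is optimal for every \(F\), and nothing is assumed on the singularities or on the normal bundle. If \(\dim Y\) is prime, the theorem applies to every surface through a cusp.

We deduce a refinement of the theorem of Corlette and Simpson. A Zariski dense rank two local system with a local monodromy of infinite order either comes from a curve or has a Hilbert modular group as monodromy, up to commensurability, provided its trace field has no subfield of index at least \(3\) other than \(\QQ\). The main step is local: an analytic germ of dimension \(d\) at a cusp carries \(d-1\) independent units in its monodromy.
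\end{abstract}

\maketitle

\section{Introduction}

Let \(F\) be a totally real number field of degree \(n \geq 2\), and let \(Y = \Lambda \backslash \HH^{n}\) be a {\em Hilbert modular variety}, where \(\Lambda \subset \PSL_{2}(F)\) is torsion free and commensurable with \(\PSL_{2}(\OO_{F})\). This is a smooth quasi-projective variety, which becomes projective after adding finitely many cusps \cite{BB66}. Up to a finite \'{e}tale base change, a family of \(n\)-dimensional abelian varieties with real multiplication by \(F\) over a smooth variety \(X\) gives a morphism \(f : X \to Y\). Its projective monodromy group is
\[
	\Gamma = f_{\ast}\, \pi_{1}(X) \subset \Lambda.
\]

Griffiths and Schmid \cite{GS75} asked whether monodromy groups are {\em arithmetic}, i.e.\ of finite index in the integral points of their Zariski closure. Since the examples of Deligne-Mostow \cite{DM86} and Nori \cite{Nor86}, we know that they can also be of infinite index, or {\em thin}. The problem has become to find geometric conditions that decide between the two behaviours (see \cite{Sar14}). Hilbert modular varieties contain many thin examples, such as modular embeddings of non-arithmetic triangle groups \cite{CW90} and Teichm\"{u}ller curves \cite{McM03}. These examples are all {\em curves}.
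\medskip

In this article, we ask what happens over a base of higher dimension, for families that degenerate somewhere. There is one evident source of subgroups of infinite index: each subfield \(K \subsetneq F\) gives a Hilbert modular subvariety of dimension \([K:\QQ]\), which passes through a cusp. We therefore set
\[
	\delta(F) := \max \big\{ [K : \QQ] \;\big|\; K \subsetneq F \text{ a subfield} \big\}.
\]
Our first result says that no non-complete subvariety of larger dimension has monodromy of infinite index.

\begin{thmintro}[= Corollary~\ref{corol:lefschetz} + Remark~\ref{rem:sharp}] \label{thm:intro1}
	Let \(Z \subset Y\) be an irreducible closed subvariety that is not complete. If \(\dim Z > \delta(F)\), then the image of \(\pi_{1}(Z_{\mathrm{reg}})\) has finite index in \(\pi_{1}(Y)\). For every \(F\), this fails in dimension \(\delta(F)\).
\end{thmintro}

Equivalently, the preimage of \(Z\) in \(\HH^{n}\) has finitely many irreducible components. Note that \(\delta(F) = 1\) if \(n\) is prime, or if the Galois closure of \(F\) has group \(\mathfrak{S}_{n}\). For these fields, {\em every} degenerating family with at least two moduli has arithmetic monodromy, however large the codimension of \(Z\).
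\medskip

Below the bound \(\delta(F)\), the question of Griffiths and Schmid is whether \(\Gamma\) is a Hilbert modular group for its {\em trace field} \(k \subset F\), the field generated by the squares of the traces. We show that this can fail only under a strong condition on \(k\).

\begin{thmintro}[= Theorem~\ref{thm:main}] \label{thm:intro2}
	Let \(f : X \to Y\) be a morphism from a smooth connected variety. Assume that the closure of \(f(X)\) in \(Y\) is not complete, and has dimension \(d \geq 2\). Then at least one of the following holds:
	\begin{enumerate}[(a)]
		\item \(\Gamma\) is commensurable with a conjugate of \(\PSL_{2}(\OO_{k})\);
		\item \(k\) has a subfield \(K\) with \([K : \QQ] \geq d\) and \([k : K] \geq 3\).
	\end{enumerate}
	In particular, \(\Gamma\) is arithmetic if \(d > n/3\), if \(n \leq 5\), or if \([k:\QQ]\) is prime.
\end{thmintro}

By the work of Corlette-Simpson \cite{CS08} and Loray-Pereira-Touzet \cite{LPT16}, a Zariski dense rank two local system on a quasi-projective manifold comes either from a curve or from a Shimura variety uniformized by a polydisk. Their theorem does not identify the monodromy group in the second case. Theorem~\ref{thm:intro2} does so in the following situation, where no integrality or Hodge structure is assumed.

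\begin{thmintro}[= Theorem~\ref{thm:ranktwo}] \label{thm:intro3}
	Let \(X\) be a quasi-projective manifold, and let \(\rho : \pi_{1}(X) \to \SL_{2}(\CC)\) be a Zariski dense representation that does not come from a curve. Assume that some local monodromy at infinity has infinite order. Then the trace field \(k\) of \(\rho\) is a totally real number field. If no subfield of \(k\) other than \(\QQ\) has index \(\geq 3\), then the projective image of \(\rho\) is commensurable with a conjugate of \(\PSL_{2}(\OO_{k})\).
\end{thmintro}

We also obtain information on curves: if \(\delta(F) = 1\), every non-complete curve in \(Y\) with thin monodromy is defined over \(\overline{\QQ}\) (Corollary~\ref{corol:qbar}).
\medskip

Let us describe the proof. A loop around a cusp contributes a translation \(z \mapsto z + \mu\) to \(\Gamma\). By a theorem of Vaserstein, it would be enough to find translations spanning \(F\) over \(\QQ\). At a given point of its boundary, a surface only provides two of them. The others are obtained by conjugating with elements \(z \mapsto \varepsilon z + \nu\), where \(\varepsilon\) is a unit. The existence of such elements is a local statement on the cusp singularities.

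\begin{thmintro}[= Theorem~\ref{thm:local}] \label{thm:intro4}
	Let \(B^{\ast}\) be an irreducible analytic germ of dimension \(d \geq 1\) at a cusp of \(Y\). Then the local monodromy group of \(B^{\ast}\) contains a non-trivial translation, and the linear parts of its elements form a group of units of rank at least \(d - 1\).
\end{thmintro}

If the rank were smaller, some product \(\prod_{j} (\Im z_{j})^{a_{j}}\) involving fewer than \(d\) coordinates would be invariant under the monodromy. Its level sets would be filled with complex curves, and we show that this contradicts the maximum principle.

\subsection{Relation to earlier work}

\begin{enumerate}
	\item For arbitrary families, the theorems of Deligne \cite{Del71} and Andr\'{e} \cite{And92} describe the Zariski closure of the monodromy group, but not its index. Arithmeticity has mostly been proved for particular families, by finding unipotent elements from explicit generators; see for instance \cite{Ven14} and the references of \cite{Sar14}. Here the input is only the dimension of the family and the existence of a degeneration.

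	\item The weak Lefschetz theorems of Nori \cite{Nor83} and Napier-Ramachandran \cite{NR98} have the same conclusion as Theorem~\ref{thm:intro1}. They require positivity of the normal bundle, or finiteness of the spaces of sections on a formal neighborhood. Since \(Y\) is non-positively curved, a subvariety has no evident reason to satisfy such conditions.

	\item The arithmetic input is the theorem of Vaserstein \cite{Vas72} (see also Liehl \cite{Lie81}). Benoist-Oh \cite{BO10} prove more generally that a Zariski dense discrete subgroup of \(\SL_{2}(\RR)^{n}\) containing an irreducible horospherical lattice is a Hilbert modular group. Our task is to produce this lattice. The device of raising a unit to a large power to clear denominators is classical; see Sharma-Venkataramana \cite{SV05}, who also deal with a quadratic extension. Chatterji-Venkataramana \cite{CV09} study groups containing a whole arithmetic subgroup of a smaller semisimple group, which we are not given here.

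	\item The use of the Schwarz lemma in Lemma~\ref{lem:disk} is Borel's argument for the monodromy theorem (see \cite{Sch73}). For the cusp of a Hilbert modular surface, the unit of Theorem~\ref{thm:intro4} is the one that corresponds to Hirzebruch's cycle of rational curves \cite{Hir73}. Coordinate foliations and units were used in a related way by Ornea-Verbitsky \cite{OV11}, to study subvarieties of Oeljeklaus-Toma manifolds.

	\item Two cases of the question of Griffiths and Schmid in rank two are {\em not} settled here. We do not treat complete subvarieties, except those covered by Proposition~\ref{prop:families}. We also do not know whether a thin group can occur in case (b) of Theorem~\ref{thm:intro2}. The first undecided non-complete case is that of a surface, for a field of degree \(6\) with a quadratic subfield.
\end{enumerate}

\subsection{Plan of the article}

\begin{enumerate}
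	\item Section~\ref{sec:notation}: we fix the notation and prove two lemmas in one complex variable.
	\item Section~\ref{sec:units}: we prove Theorem~\ref{thm:intro4}, and transfer it to algebraic subvarieties.
	\item Section~\ref{sec:groups}: we give a criterion of arithmeticity, from which we deduce Theorems~\ref{thm:intro1} and~\ref{thm:intro2}.
	\item Section~\ref{sec:applications}: we prove Theorem~\ref{thm:intro3}, then discuss subvarieties moving in families and an explicit example.
\end{enumerate}

\section{Notation and preliminary facts} \label{sec:notation}

All varieties are complex and quasi-projective. We write \(\HH\) for the upper half-plane and \(\Delta\) for the unit disk. A {\em lattice} of a number field is a finitely generated subgroup that spans it over \(\QQ\).

\subsection{Hilbert modular varieties and their cusps} \label{sec:cusps}

The images of \(x \in F\) under the \(n\) real embeddings are denoted by \(x_{1}, \dotsc, x_{n}\). These embeddings define the action of \(\PSL_{2}(F)\) on \(\HH^{n}\), and we let \(p : \HH^{n} \to Y\) be the quotient map. The Baily-Borel compactification \(Y^{\ast}\) is obtained by adding to \(Y\) the finite set of cusps \(\Lambda \backslash \PP^{1}(F)\).

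We regard the elements of \(\Lambda\) as M\"{o}bius transformations of \(\PP^{1}(F)\). A {\em change of coordinate} is a conjugation by \(\PGL_{2}(F)\). It preserves \(\PSL_{2}(F)\) and the commensurability class of \(\Lambda\). After a conjugation by \(\PSL_{2}(F)\), any given cusp is the class of \(\infty\). We let \(\Lambda_{\infty}\) be the stabilizer of \(\infty\), and put
\[
	N(z) := \prod_{j=1}^{n} \Im z_{j},
	\qquad
	\Omega_{C} := \{ z \in \HH^{n} \;|\; N(z) > C \}.
\]
We will use the following standard facts (see \cite[Chapters I and II]{Fre90}).
\begin{enumerate}[(C1)]
	\item The elements of \(\Lambda_{\infty}\) have the form \(z \mapsto \varepsilon z + \mu\), where \(\mu \in F\) and \(\varepsilon\) is a totally positive unit. In particular, they preserve \(N\). The translations in \(\Lambda\) form a lattice of \(F\).
	\item For \(C \gg 0\), the quotient \(V_{C} := \Lambda_{\infty} \backslash \Omega_{C}\) is an open subset of \(Y\). The sets \(V_{C}^{\ast} := V_{C} \cup \{\infty\}\) form a basis of open neighborhoods of the cusp in \(Y^{\ast}\).
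	\item For \(0 < C_{0} \leq C_{1}\), the set \(\{ C_{0} \leq N \leq C_{1} \}\) is compact modulo \(\Lambda_{\infty}\).
\end{enumerate}

\begin{defi}
	Let \(\Gamma \subset \Lambda\) be a subgroup. We set
	\begin{align*}
		M(\Gamma) & := \{ \mu \in F \;|\; (z \mapsto z + \mu) \in \Gamma \}, \\
		U(\Gamma) & := \{ \varepsilon \in \OO_{F}^{\times} \;|\; (z \mapsto \varepsilon z + \nu) \in \Gamma \text{ for some } \nu \in F \}.
	\end{align*}
	The {\em trace field} of \(\Gamma\) is the field \(k\) generated by the numbers \(\tr(g)^{2}/\det(g)\), for \(g \in \Gamma\). We say that \(\Gamma\) is a {\em Hilbert modular group} if it is commensurable with \(\PSL_{2}(\OO_{k})\) after a change of coordinate.
\end{defi}

Such a group is arithmetic in the sense of the introduction. Conjugating a translation by an affine map, we see that
\begin{equation} \label{eq:stable}
	\varepsilon\, M(\Gamma) = M(\Gamma) \quad \text{for all } \varepsilon \in U(\Gamma).
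\end{equation}

\subsection{Monodromy groups} \label{sec:monodromy}

Let \(Z \subset Y\) be an irreducible closed subvariety. The irreducible components of \(p^{-1}(Z)\) are the closures of the connected components of \(p^{-1}(Z_{\mathrm{reg}})\). Hence the image \(\Gamma_{Z}\) of \(\pi_{1}(Z_{\mathrm{reg}})\) in \(\Lambda\), which is defined up to conjugation, is the stabilizer of one irreducible component.

Let now \(X\) be smooth and connected, and let \(f : X \to Y\) be a morphism such that \(Z\) is the closure of \(f(X)\). Then \(f_{\ast} \pi_{1}(X)\) is a subgroup of finite index of \(\Gamma_{Z}\). Indeed, \(\pi_{1}(f^{-1}(Z_{\mathrm{reg}}))\) surjects onto \(\pi_{1}(X)\), and a dominant morphism between smooth connected varieties has finite index image on fundamental groups.

\subsection{Two lemmas in one complex variable}

\begin{lem} \label{lem:maximum}
	Let \(g\) be a non-constant holomorphic map from a connected Riemann surface to \(\HH^{n}\). Then \(- \log N \circ g\) is subharmonic and has no local maximum.
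\end{lem}

\begin{proof}
	In a local coordinate, the Laplacian of this function is \(\sum_{j} |g_{j}'|^{2} / (\Im g_{j})^{2} \geq 0\). Near a local maximum, the function would be constant by the maximum principle. All the \(g_{j}'\) would then vanish on an open set.
\end{proof}

The second lemma describes holomorphic maps from a punctured disk.

\begin{lem} \label{lem:disk}
	Let \(h : \HH \to \HH^{n}\) be holomorphic, with \(h(w + 1) = \gamma \cdot h(w)\) for some \(\gamma \in \Lambda_{\infty}\). Then \(\gamma\) is a translation \(z \mapsto z + \mu\). Moreover, as \(\Im w \to + \infty\):
	\begin{enumerate}[(i)]
		\item if \(\mu = 0\), each \(\Im h_{j}(w)\) tends to a finite positive limit;
		\item if \(\mu \neq 0\), each \(\Im h_{j}(w)\) tends to \(+\infty\).
	\end{enumerate}
\end{lem}

\begin{proof}
	The function \(\log \Im\) is \(1\)-Lipschitz for the hyperbolic distance on \(\HH\). By the Schwarz-Pick lemma, we get
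	\begin{equation} \label{eq:schwarz}
		\big| \log \Im h_{j}(u + iv) - \log \Im h_{j}(u' + iv) \big| \leq \frac{1}{v}
		\qquad (u, u' \in [0, 1],\ v > 0).
	\end{equation}
	Write \(\gamma \cdot z = \varepsilon z + \mu\). For \((u, u') = (1, 0)\), the left hand side equals \(|\log \varepsilon_{j}|\). Letting \(v \to + \infty\) gives \(\varepsilon = 1\).

	The holomorphic function \(h_{j}(w) - \mu_{j} w\) is then \(1\)-periodic, so its mean on \([0,1] + iv\) does not depend on \(v\). Thus
	\[
		\int_{0}^{1} \Im h_{j}(u + iv)\, du = \mu_{j} v + c_{j}
	\]
	for some \(c_{j} \in \RR\). This is positive for all \(v > 0\). Hence \(\mu_{j} \geq 0\), and \(c_{j} > 0\) if \(\mu_{j} = 0\). By \eqref{eq:schwarz} and periodicity, the ratio \(\Im h_{j}(u + iv) / (\mu_{j} v + c_{j})\) tends to \(1\) uniformly in \(u \in \RR\). Finally, \(\mu\) belongs to the field \(F\), so either all the \(\mu_{j}\) vanish or none does.
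\end{proof}

\section{Units in the monodromy at a cusp} \label{sec:units}

\subsection{The local statement}

We fix \(C\) as in (C2), and the following data.
\begin{enumerate}
	\item \(B^{\ast} \subset V_{C}^{\ast}\) is an irreducible closed analytic subset of dimension \(d \geq 1\) containing the cusp, and \(B := B^{\ast} - \{\infty\}\).
	\item \(\widetilde{B} \subset \Omega_{C}\) is an irreducible component of the preimage of \(B\).
	\item \(P \subset \Lambda_{\infty}\) is the stabilizer of \(\widetilde{B}\), i.e.\ the image of \(\pi_{1}(B_{\mathrm{reg}})\).
\end{enumerate}

\begin{thm} \label{thm:local}
	One has \(M(P) \neq 0\) and \(\rk U(P) \geq d - 1\).
\end{thm}

\begin{proof}
	{\em Step 1. For \(C < C_{0} \leq C_{1}\), the set \(\widetilde{B} \cap \{C_{0} \leq N \leq C_{1}\}\) is compact modulo \(P\).} By (C3), there is a compact set \(L\) with \(\Lambda_{\infty} \cdot L = \{C_{0} \leq N \leq C_{1}\}\). The irreducible components of an analytic set form a locally finite family, so only finitely many translates \(\gamma_{1} \widetilde{B}, \dotsc, \gamma_{m} \widetilde{B}\) meet \(L\). Let \(z \in \widetilde{B}\), and let \(\gamma \in \Lambda_{\infty}\) be such that \(\gamma z \in L\). Then \(\gamma \widetilde{B} = \gamma_{l} \widetilde{B}\) for some \(l\). The element \(\gamma_{l}^{-1} \gamma\) lies in \(P\), and sends \(z\) into the compact set \(\widetilde{B} \cap \gamma_{l}^{-1} L\). This proves the claim.
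	\medskip

	\noindent
	{\em Step 2. An arc going to the cusp.} Choose a holomorphic map \(g : \Delta \to B^{\ast}\) with \(g(0) = \infty\) and \(g(\Delta - \{0\}) \subset B_{\mathrm{reg}}\). Let \(\widetilde{B}^{\circ}\) be the connected component of the preimage of \(B_{\mathrm{reg}}\) whose closure is \(\widetilde{B}\). We lift \(w \mapsto g(e^{2i\pi w})\) to a map \(h : \HH \to \widetilde{B}^{\circ}\). Then \(h(w + 1) = \gamma \cdot h(w)\) for some \(\gamma \in \Lambda_{\infty}\), which preserves \(\widetilde{B}^{\circ}\) and so belongs to \(P\).

	By (C2), \(N(h(w))\) tends to \(+\infty\) with \(\Im w\). We are therefore in case (ii) of Lemma~\ref{lem:disk}. This shows that \(M(P) \neq 0\), and that
	\begin{equation} \label{eq:allinfinite}
		\Im h_{j}(w) \underset{\Im w \to + \infty}{\longrightarrow} + \infty
		\quad \text{for every } j \in \{1, \dotsc, n\}.
	\end{equation}

	\noindent
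	{\em Step 3. An invariant function depending on few coordinates.} Let \(r := \rk U(P)\), and let \(\Pi\) be the set of all \(a \in \RR_{\geq 0}^{n}\) such that
	\[
		\sum_{j} a_{j} = 1
		\qquad \text{and} \qquad
		\sum_{j} a_{j} \log \varepsilon_{j} = 0 \quad \text{for all } \varepsilon \in U(P).
	\]
	This is a compact polytope. It contains \((\frac{1}{n}, \dotsc, \frac{1}{n})\), because totally positive units have norm \(1\). Since \(\Pi\) is cut out in \(\RR_{\geq 0}^{n}\) by \(r + 1\) affine equations, each of its vertices has at most \(r + 1\) non-zero coordinates. Let \(a\) be a vertex, let \(J := \{ j \;|\; a_{j} > 0\}\), and set
	\[
		\varphi(z) := \sum_{j \in J} a_{j} \log \Im z_{j}.
	\]
	This function is \(P\)-invariant, and \(\varphi(h(w)) \to + \infty\) by \eqref{eq:allinfinite}.
	\medskip

	\noindent
	{\em Step 4. We minimize \(N\) on a level set of \(\varphi\).} Fix \(C_{0} > C\). By Step~1, there is a constant \(A\) such that \(\varphi \leq A\) on \(\widetilde{B} \cap \{N = C_{0}\}\). Taking a point far enough on the arc \(h\), we find \(z^{1} \in \widetilde{B}\) with \(N(z^{1}) > C_{0}\) and \(\varphi(z^{1}) > A\). Consider
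	\[
		S := \big\{ z \in \widetilde{B} \;\big|\; N(z) \geq C_{0},\ \varphi(z) = \varphi(z^{1}) \big\}.
	\]
	This set is closed and \(P\)-invariant, and it does not meet \(\{N = C_{0}\}\). By Step~1 with \(C_{1} = N(z^{1})\), the function \(N\) attains its minimum on \(S\) at some point \(z^{0}\). One has \(N(z^{0}) > C_{0}\).
	\medskip

	\noindent
	{\em Step 5. Conclusion.} Suppose that \(r \leq d - 2\), so that \(|J| \leq d - 1\). Since \(\widetilde{B}\) has pure dimension \(d\), the analytic set
	\[
		E := \{ z \in \widetilde{B} \;|\; z_{j} = z_{j}^{0} \text{ for all } j \in J \}
	\]
	has dimension at least \(d - |J| \geq 1\) at \(z^{0}\). Hence there is a non-constant holomorphic map \(g_{0} : \Delta \to E\) with \(g_{0}(0) = z^{0}\). The function \(\varphi\) is constant on \(E\), and \(N > C_{0}\) near \(z^{0}\), so \(g_{0}\) sends a neighborhood of \(0\) into \(S\). It follows that \(- \log N \circ g_{0}\) has a local maximum at \(0\), which contradicts Lemma~\ref{lem:maximum}.
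\end{proof}

\subsection{The global statement}

Let \(X\) be a smooth connected variety, let \(f : X \to Y\) be a non-constant morphism, and let \(\Gamma := f_{\ast} \pi_{1}(X)\). We denote by \(Z\) the closure of \(f(X)\) in \(Y\), and by \(d\) its dimension.

\begin{corol} \label{corol:global}
	Assume that \(Z\) is not complete. Then, after a conjugation by \(\PSL_{2}(F)\), one has \(M(\Gamma) \neq 0\) and \(\rk U(\Gamma) \geq d - 1\).
\end{corol}

\begin{proof}
	The closure \(Z^{\ast}\) of \(Z\) in \(Y^{\ast}\) contains a cusp, which we may take to be \(\infty\). Let \(B^{\ast}\) be an irreducible component of \(Z^{\ast} \cap V_{C}^{\ast}\) through this point, and let \(\widetilde{B}\), \(P\) be as above. Since \(\dim \widetilde{B} = d\), the set \(\widetilde{B}\) lies in a unique irreducible component of \(p^{-1}(Z)\), which is therefore stabilized by \(P\). Thus \(P \subset \Gamma_{Z}\), for a suitable choice of \(\Gamma_{Z}\) in its conjugacy class. By Section~\ref{sec:monodromy}, the corresponding conjugate of \(\Gamma\) contains a finite index subgroup of \(P\), and we apply Theorem~\ref{thm:local}.
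\end{proof}

The next fact is known: it follows from Deligne's semisimplicity theorem \cite{Del71} (compare with \cite[Theorem~3.1]{Mem26}). We give a direct proof.

\begin{lem} \label{lem:nofixed}
	The group \(\Gamma\) fixes no point of \(\PP^{1}(F)\).
\end{lem}

\begin{proof}
	Otherwise, we may assume that \(\Gamma \subset \Lambda_{\infty}\). Choose a smooth connected curve \(R\) mapping to \(X\), on which \(f\) is not constant. The map \(R \to Y\) lifts to \(\Lambda_{\infty} \backslash \HH^{n}\), so \(- \log N\) induces a function on \(R\). By Lemma~\ref{lem:maximum}, this function is subharmonic and not constant. By Lemma~\ref{lem:disk}, it is bounded from above near each puncture. It thus extends to a non-constant subharmonic function on a compact Riemann surface, which is absurd.
\end{proof}

\section{Arithmeticity of the monodromy group} \label{sec:groups}

We will use the following theorem, which we state only in the totally real case.

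\begin{thm}[Vaserstein \cite{Vas72}, see also \cite{Lie81}] \label{thm:vaserstein}
	Let \(K \neq \QQ\) be a totally real number field, and let \(\mathfrak{a} \subset \OO_{K}\) be a non-zero ideal. The matrices
	\(\left(\begin{smallmatrix} 1 & x \\ 0 & 1 \end{smallmatrix}\right)\) and
	\(\left(\begin{smallmatrix} 1 & 0 \\ x & 1 \end{smallmatrix}\right)\), for \(x \in \mathfrak{a}\),
	generate a subgroup of finite index of \(\SL_{2}(\OO_{K})\).
\end{thm}

Any two lattices of \(K\) contain a common non-zero ideal of \(\OO_{K}\). Thus, if a group contains the transformations \(s \mapsto s + x\) and \(\frac{1}{s} \mapsto \frac{1}{s} + x'\) for all \(x\), \(x'\) in two lattices of \(K\), then it contains a finite index subgroup of \(\PSL_{2}(\OO_{K})\), acting in the coordinate \(s\).

\subsection{The field of definition}

The following lemma is standard; we include a short proof.

\begin{lem} \label{lem:field}
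	Let \(\Gamma \subset \Lambda\) be a subgroup with trace field \(k\). Assume that \(M(\Gamma) \neq 0\) and that \(\Gamma\) does not fix \(\infty\). Then, after an affine change of coordinate, one has \(1 \in M(\Gamma)\) and \(\Gamma \subset \PGL_{2}(k)\).
\end{lem}

\begin{proof}
	Choose the coordinate so that \(1 \in M(\Gamma)\) and \(0 \in \Gamma \cdot \infty\). Then \(\Gamma\) contains the classes of
	\(T = \left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right)\) and of a conjugate
	\(T' = \left(\begin{smallmatrix} 1 & 0 \\ e & 1 \end{smallmatrix}\right)\), with \(e \neq 0\). Let
	\(g = \left(\begin{smallmatrix} a & b \\ c & a' \end{smallmatrix}\right) \in \SL_{2}(F)\) represent an element of \(\Gamma\). For \(l, m \in \ZZ\), one has
	\[
		Q(l, m) := \tr(T^{l} T'^{m} g) = (a + a') + c\, l + e b\, m + e a\, l m.
	\]
	The polynomial \(Q^{2}\) maps \(\ZZ^{2}\) to \(k\), so its coefficients lie in \(k\). Let \(Q_{1}\) be the quotient of \(Q\) by its leading coefficient, for the lexicographic order. Then \(Q_{1}\) is the unique monic square root of a polynomial with coefficients in \(k\). By Galois invariance, its own coefficients lie in \(k\).

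	Hence \((a + a', c, eb, ea)\) is proportional to a vector of \(k^{4}\). Taking \(g = 1\) gives \(e \in k\). It follows that every \(g\) is proportional to a matrix with entries in \(k\).
\end{proof}

\subsection{Groups containing a translation and a unit}

\begin{prop} \label{prop:criterion}
	Let \(\Gamma \subset \Lambda\) be a subgroup with trace field \(k\). Assume that \(\Gamma\) does not fix \(\infty\), that \(M(\Gamma) \neq 0\) and that \(U(\Gamma) \neq \{1\}\). Then the field \(K := \QQ(U(\Gamma))\) is contained in \(k\). If \([k : K] \leq 2\), then \(\Gamma\) is a Hilbert modular group.
\end{prop}

\begin{proof}
	{\em Step 1. It suffices to show that the translations span \(k\).} An affine change of coordinate does not modify \(U(\Gamma)\). By Lemma~\ref{lem:field}, we may thus assume that \(\Gamma \subset \PGL_{2}(k)\) and that \(M := M(\Gamma)\) contains \(1\). In particular \(K \subset k\) and \(M \subset k\). Note that \(K \neq \QQ\), since \(K\) contains a totally positive unit other than \(1\). The group \(M\) is finitely generated by (C1), and \(W := \QQ \cdot M\) is a \(K\)-vector subspace of \(k\) by \eqref{eq:stable}.

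	For a point \(q \neq \infty\) of the orbit \(\Gamma \cdot \infty\), let \(M_{q}\) be the set of those \(x \in F\) for which \(\Gamma\) contains the transformation
	\[
		\frac{1}{z - q} \longmapsto \frac{1}{z - q} + x.
	\]
	If \(q = g \cdot \infty\) with \(g \in \Gamma\), then \(1/(g z - q)\) is an affine function of \(z\) with coefficients in \(k\). Hence
	\begin{equation} \label{eq:Mq}
		M_{q} = c\, M \quad \text{for some } c \in k^{\times}.
	\end{equation}
	In the same way, if \(A \in \Gamma\) is an affine map with linear part \(\eta\), then
	\begin{equation} \label{eq:MAq}
		M_{A q} = \eta^{-1} M_{q}.
	\end{equation}

	Suppose that \(W = k\). Then \(M\) and \(M_{q}\) are lattices of \(k\). By Theorem~\ref{thm:vaserstein}, the group \(\Gamma\) contains a finite index subgroup of \(\PSL_{2}(\OO_{k})\) in the coordinate \(s = z - q\). On the other hand, \(\Gamma\) is contained in \(\Lambda \cap \PGL_{2}(k)\). This is an arithmetic subgroup of \(\PGL_{2}(k)\), and so is commensurable with \(\PSL_{2}(\OO_{k})\). Thus \(\Gamma\) is a Hilbert modular group.

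	This settles the case \(K = k\). It remains to derive a contradiction from the assumptions
	\[
		[k : K] = 2 \qquad \text{and} \qquad W = K.
	\]

	\noindent
	{\em Step 2. Homotheties centered at the points of \(K\).} Choose an affine map \(\theta \in \Gamma\) with linear part \(\varepsilon \neq 1\); note that \(\varepsilon\) has infinite order. After translating the coordinate by an element of \(k\), we have \(\theta(z) = \varepsilon z\).

	Let \(y \in K\), and let \(m \geq 1\) be an integer with \(m y \in M\). By \eqref{eq:stable}, multiplication by \(\varepsilon\) permutes the finite group \(\frac{1}{m} M / M\). Hence \((1 - \varepsilon^{j}) y \in M\) for some \(j \geq 1\), and \(\Gamma\) contains the map
	\begin{equation} \label{eq:homothety}
		\theta_{y} : z \longmapsto \varepsilon^{j} z + (1 - \varepsilon^{j}) y = y + \varepsilon^{j}(z - y).
	\end{equation}

	\noindent
	{\em Step 3. Choice of a second parabolic point.} The orbit \(\Gamma \cdot \infty\) is infinite. If it were contained in \(\PP^{1}(K)\), each element of \(\Gamma\) would send three points of \(\PP^{1}(K)\) into \(\PP^{1}(K)\). We would get \(\Gamma \subset \PGL_{2}(K)\), hence \(k = K\). We may therefore choose \(q \in \Gamma \cdot \infty\) with \(q \in k - K\). Let \(c\) be as in \eqref{eq:Mq}. We distinguish two cases.
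	\medskip

	\noindent
	{\em Step 4. The case \(c \in K\).} Both \(M\) and \(M_{q}\) are then lattices of \(K\). By Theorem~\ref{thm:vaserstein} in the coordinate \(s = z - q\), the group \(\Gamma\) contains the map \(z \mapsto q + \varepsilon^{j}(z - q)\) for some \(j \geq 1\). Its composition with \(\theta^{-j}\) is the translation by \((1 - \varepsilon^{j}) q\). This number is not in \(K\), which contradicts \(W = K\).
	\medskip

	\noindent
	{\em Step 5. The case \(c \notin K\).} Since \([k : K] = 2\), we can write \(q = y + x c^{-1}\) with \(x, y \in K\) and \(x \neq 0\). Let \(q' := \theta_{y}(q)\), with \(\theta_{y}\) as in \eqref{eq:homothety}, and put
	\[
		t := q - q' = (1 - \varepsilon^{j})\, x\, c^{-1}.
	\]
	Then \(t \notin K\), while \(t M_{q}\) and \(t M_{q'}\) are lattices of \(K\) by \eqref{eq:Mq} and \eqref{eq:MAq}. Consider the coordinate \(s = \frac{z - q'}{z - q}\). One has
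	\[
		s = 1 + \frac{t}{z - q},
		\qquad
		\frac{1}{s} = 1 - \frac{t}{z - q'}.
	\]
	So \(\Gamma\) contains the translations of \(s\) by \(t M_{q}\), and those of \(\frac{1}{s}\) by \(t M_{q'}\). By Theorem~\ref{thm:vaserstein}, it contains a finite index subgroup of \(\PSL_{2}(\OO_{K})\) in the coordinate \(s\). In particular, it contains
	\[
		\frac{1}{s - 1} \longmapsto \frac{1}{s - 1} + l
	\]
	for some integer \(l \geq 1\). Since \(\frac{1}{s - 1} = \frac{z - q}{t}\), this map is \(z \mapsto z + l t\). As \(t \notin K\), we have again contradicted \(W = K\).
\end{proof}

\subsection{Proof of the main results}

\begin{thm} \label{thm:main}
	Let \(f : X \to Y\) be a morphism from a smooth connected variety, such that the closure of \(f(X)\) in \(Y\) is not complete and has dimension \(d \geq 2\). Let \(k\) be the trace field of \(\Gamma = f_{\ast} \pi_{1}(X)\). Then \(k\) has a subfield \(K\) with \([K : \QQ] \geq d\), such that either \([k : K] \geq 3\) or \(\Gamma\) is a Hilbert modular group.
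\end{thm}

\begin{proof}
	By Corollary~\ref{corol:global} and Lemma~\ref{lem:nofixed}, a conjugate of \(\Gamma\) satisfies the hypotheses of Proposition~\ref{prop:criterion}, with \(\rk U(\Gamma) \geq d - 1 \geq 1\). The field \(K = \QQ(U(\Gamma))\) is totally real, so its group of units has rank \([K : \QQ] - 1\) by Dirichlet's theorem. Hence \([K : \QQ] \geq d\), and Proposition~\ref{prop:criterion} gives the alternative.
\end{proof}

\begin{corol} \label{corol:lefschetz}
	Let \(Z \subset Y\) be an irreducible closed subvariety that is not complete. If \(\dim Z > \delta(F)\), then \(\Gamma_{Z}\) has finite index in \(\Lambda\).
\end{corol}

\begin{proof}
	Since \(\delta(F) \geq 1\), we can apply Theorem~\ref{thm:main} to \(X = Z_{\mathrm{reg}}\). The field \(K\) has degree greater than \(\delta(F)\), so \(K = k = F\). Thus \(\Gamma_{Z}\) is commensurable with \(\Lambda\).
\end{proof}

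\begin{rem} \label{rem:sharp}
	Let \(K \subsetneq F\) be a subfield of degree \(d\). Restricting the embeddings of \(F\) to \(K\) defines a diagonal map \(\HH^{d} \to \HH^{n}\), and a morphism
	\[
		\big(\Lambda \cap \PSL_{2}(K)\big) \backslash \HH^{d} \longrightarrow Y.
	\]
	The closure \(Z\) of its image has dimension \(d\). It is not complete, because \(N\) is unbounded on \(\HH^{d}\). By Section~\ref{sec:monodromy}, the group \(\Gamma_{Z}\) is commensurable with \(\PSL_{2}(\OO_{K})\). It has infinite index in \(\Lambda\), and \(\rk U(\Gamma_{Z}) = d - 1\). So the bounds of Corollary~\ref{corol:lefschetz} and of Theorem~\ref{thm:local} are both optimal.
\end{rem}

\section{Applications} \label{sec:applications}

\subsection{Local systems of rank two}

Let \(X\) be a connected quasi-projective manifold, and let \(\rho : \pi_{1}(X) \to \SL_{2}(\CC)\) be a Zariski dense representation. We say that \(\rho\) {\em comes from a curve} if, on some finite \'{e}tale cover of \(X\), its projectivization factors through a morphism to an orbicurve. Its {\em trace field} is the field generated by the numbers \(\tr(\rho(\gamma))^{2}\). This field does not change when \(X\) is replaced by a finite \'{e}tale cover \cite{Vin71}. A {\em local monodromy at infinity} is the image of a small loop around a boundary component of a simple normal crossing compactification.

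Recall that a {\em polydisk Shimura orbifold} is attached to a totally imaginary quadratic extension \(L\) of a totally real field \(F\), and to a skew-hermitian form \(\Phi\) on \(L^{2}\). It is the quotient of the symmetric space of \(\mathrm{U}(\Phi)\) by the stabilizer of an \(\OO_{L}\)-lattice. Its {\em tautological representations} are given by the complex embeddings of \(L\).

\begin{thm}[{\cite[Theorem~2]{CS08}, \cite[Corollary~B]{LPT16}}] \label{thm:CS}
	If the projectivization of \(\rho\) does not factor through an orbicurve, then \(\rho\) is quasi-unipotent at infinity, and its projectivization is the pull-back of a tautological representation by a morphism from \(X\) to a polydisk Shimura orbifold.
\end{thm}

\begin{thm} \label{thm:ranktwo}
	Assume that \(\rho\) does not come from a curve, and that some local monodromy at infinity has infinite order. Then the trace field \(k\) of \(\rho\) is a totally real number field. Either \(k\) has a subfield \(K \neq \QQ\) with \([k : K] \geq 3\), or the image of \(\rho\) in \(\PSL_{2}(\CC)\) is commensurable with a conjugate of \(\PSL_{2}(\OO_{k})\).
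\end{thm}

\begin{proof}
	{\em Step 1. We construct a morphism to a Hilbert modular variety.} Apply Theorem~\ref{thm:CS}. The group \(\mathrm{PU}(\Phi)\) is an \(F\)-form of \(\PGL_{2}\). A power of the given local monodromy is a non-trivial unipotent \(F\)-point of this group, so the form is split. Its symmetric space is then a product of \([F : \QQ]\) upper or lower half-planes. After a change of coordinate \(z \mapsto x z\), where \(x \in F^{\times}\) has suitable signs, they are all upper half-planes.

	The Shimura orbifold therefore has a finite \'{e}tale cover of the form \(Y = \Lambda \backslash \HH^{n}\), where we allow \(n = 1\) for the moment. Pulling it back gives a connected finite \'{e}tale cover \(X' \to X\) and a morphism \(f : X' \to Y\). On \(\pi_{1}(X')\), the projectivization of \(\rho\) is conjugate to the composition of \(f_{\ast}\) with an embedding of \(F\). This embedding identifies the trace field of \(f_{\ast} \pi_{1}(X')\) with \(k\), which is thus totally real.
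	\medskip

	\noindent
	{\em Step 2. We check the hypotheses of Theorem~\ref{thm:main}.} Let \(Z\) be the closure of \(f(X')\). It is not a point, since \(\rho\) is Zariski dense. If it were a curve, \(f\) would factor through its normalization, and \(\rho\) would come from a curve. So \(n \geq \dim Z \geq 2\).

	A power of the given local monodromy is represented by a small loop around a puncture of a smooth algebraic curve mapping to \(X'\). If \(Z\) were complete, the morphism from this curve to \(Y\) would extend across the puncture. The loop would then be trivial in \(\Lambda\), whereas it has infinite order. Thus \(Z\) is not complete, and Theorem~\ref{thm:main} gives the result.
\end{proof}

\subsection{Subvarieties moving in a family}

Corollary~\ref{corol:lefschetz} also controls subvarieties of smaller dimension, complete or not, provided they sweep out a large enough non-complete subvariety. Let us call a morphism \(g : X \to S\) of smooth connected varieties a {\em good family} if it is the complement of a relative normal crossing divisor in a smooth proper family over \(S\). Such a morphism is a topological fiber bundle. By resolution of singularities and generic smoothness, any dominant morphism of smooth connected varieties is a good family over a dense open subset of \(S\). If \(g\) is defined over \(\overline{\QQ}\), this open subset can be chosen over \(\overline{\QQ}\).

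\begin{prop} \label{prop:families}
	Let \(g : X \to S\) be a good family, and let \(f : X \to Y\) be a morphism. Assume that the closure of \(f(X)\) is not complete, and has dimension greater than \(\delta(F)\). Let \(X_{s}\) be a connected component of a fiber of \(g\) on which \(f\) is not constant. Then \(f_{\ast} \pi_{1}(X_{s})\) has finite index in \(\Lambda\).
\end{prop}

\begin{proof}
	By Corollary~\ref{corol:lefschetz} and Section~\ref{sec:monodromy}, the group \(\Gamma = f_{\ast} \pi_{1}(X)\) has finite index in \(\Lambda\). It is therefore an irreducible lattice of \(\PSL_{2}(\RR)^{n}\), with \(n \geq 2\). The image of \(\pi_{1}(X_{s})\) in \(\pi_{1}(X)\) is the kernel of \(g_{\ast}\), so \(f_{\ast} \pi_{1}(X_{s})\) is normal in \(\Gamma\). It is not trivial, by Lemma~\ref{lem:nofixed}. By Margulis' normal subgroup theorem \cite[Chapter~IV]{Mar91}, a non-trivial normal subgroup of such a lattice has finite index.
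\end{proof}

Recall that \(Y\) has a model over \(\overline{\QQ}\), which we now fix.

\begin{corol} \label{corol:qbar}
	Let \(Z \subset Y\) be an irreducible closed subvariety of dimension \(\delta(F)\) that is not complete. If \(\Gamma_{Z}\) has infinite index in \(\Lambda\), then \(Z\) is defined over \(\overline{\QQ}\).
\end{corol}

\begin{proof}
	We spread out \(Z\). There are a smooth irreducible variety \(S\) and an irreducible closed subvariety \(\mathcal{Z} \subset Y \times S\), both defined over \(\overline{\QQ}\), such that \(Z\) is the fiber over a point \(s \in S(\CC)\) lying in no proper closed \(\overline{\QQ}\)-subvariety. Let \(X \subset \mathcal{Z}\) be the open set where the projection to \(S\) is smooth. Shrinking \(S\) over \(\overline{\QQ}\) does not remove \(s\), so we may assume that \(X \to S\) is a good family. Its fiber over \(s\) is \(Z_{\mathrm{reg}}\).

	The closure \(Z'\) of the image of \(X\) in \(Y\) is irreducible and defined over \(\overline{\QQ}\). It contains \(Z\), so it is not complete. Proposition~\ref{prop:families} forces \(\dim Z' \leq \delta(F)\), hence \(Z = Z'\).
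\end{proof}

When \(\delta(F) = 1\), it follows that \(Y\) contains at most countably many non-complete curves with thin monodromy.

\subsection{An example: Mestre's families}

Let \(\ell \geq 5\) be a prime number, and let \(F = \QQ(\cos \frac{2\pi}{\ell})\), of degree \(n = \frac{\ell - 1}{2}\). Let \(u\) be the rational function induced on the abscissas by an isogeny of degree \(\ell\) between two elliptic curves. Mestre \cite{Mes91} showed that the curves
\[
	y^{2} = u(x) - T
\]
form a two-dimensional family of hyperelliptic curves of genus \(n\), as the isogeny and \(T \in \CC\) vary, and that their Jacobians have real multiplication by \(F\) (see also \cite{Ell01}). When \(T\) tends to a finite branch value of \(u\), the curve degenerates to a rational curve with \(n\) nodes. The corresponding surface in the Hilbert modular variety is therefore not complete.

If \(n\) is prime, as for \(\ell = 5, 7, 11, 23, 47, 59\), Corollary~\ref{corol:lefschetz} shows that the projective monodromy group of this family is commensurable with \(\PSL_{2}(\OO_{F})\). No monodromy matrix has to be computed.

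\begin{thebibliography}{McM03}

\bibitem[And92]{And92} Y. Andr\'{e}, \emph{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[BB66]{BB66} W. L. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. \textbf{84} (1966), 442--528.

\bibitem[BO10]{BO10} Y. Benoist and H. Oh, \emph{Discreteness criterion for subgroups of products of \(\SL(2)\)}, Transform. Groups \textbf{15} (2010), 503--515.

\bibitem[CS08]{CS08} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008), 1271--1331.

\bibitem[CV09]{CV09} I. Chatterji and T. N. Venkataramana, \emph{Discrete linear groups containing arithmetic groups}, arXiv:0905.1813.

\bibitem[CW90]{CW90} P. Cohen and J. Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. \textbf{56} (1990), 93--110.

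\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'{e}orie de Hodge, II}, Publ. Math. IH\'{E}S \textbf{40} (1971), 5--57.

\bibitem[DM86]{DM86} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'{E}S \textbf{63} (1986), 5--89.

\bibitem[Ell01]{Ell01} J. S. Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math. \textbf{162} (2001), 243--271.

\bibitem[Fre90]{Fre90} E. Freitag, \emph{Hilbert modular forms}, Springer, 1990.

\bibitem[GS75]{GS75} P. Griffiths and W. Schmid, \emph{Recent developments in Hodge theory: a discussion of techniques and results}, in Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975, 31--127.

\bibitem[Hir73]{Hir73} F. Hirzebruch, \emph{Hilbert modular surfaces}, Enseign. Math. \textbf{19} (1973), 183--281.

\bibitem[Lie81]{Lie81} B. Liehl, \emph{On the group \(\SL_{2}\) over orders of arithmetic type}, J. Reine Angew. Math. \textbf{323} (1981), 153--171.

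\bibitem[LPT16]{LPT16} F. Loray, J. V. Pereira and F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'{E}c. polytech. Math. \textbf{3} (2016), 263--308.

\bibitem[Mar91]{Mar91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[McM03]{McM03} C. T. McMullen, \emph{Billiards and Teichm\"{u}ller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem[Mem26]{Mem26} S. Memariansorkhabi, \emph{Sparsity of rational points on torsion level covers of Hilbert modular varieties}, arXiv:2609.30033.

\bibitem[Mes91]{Mes91} J.-F. Mestre, \emph{Familles de courbes hyperelliptiques \`{a} multiplications r\'{e}elles}, in Arithmetic algebraic geometry (Texel, 1989), Progr. Math. \textbf{89}, Birkh\"{a}user, 1991, 193--208.

\bibitem[Nor83]{Nor83} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'{E}cole Norm. Sup. \textbf{16} (1983), 305--344.

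\bibitem[Nor86]{Nor86} M. V. Nori, \emph{A non-arithmetic monodromy group}, C. R. Acad. Sci. Paris S\'{e}r. I \textbf{302} (1986), 71--72.

\bibitem[NR98]{NR98} T. Napier and M. Ramachandran, \emph{The \(L^{2}\) \(\overline{\partial}\)-method, weak Lefschetz theorems, and the topology of K\"{a}hler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem[OV11]{OV11} L. Ornea and M. Verbitsky, \emph{Oeljeklaus-Toma manifolds admitting no complex subvarieties}, Math. Res. Lett. \textbf{18} (2011), 747--754.

\bibitem[Sar14]{Sar14} P. Sarnak, \emph{Notes on thin matrix groups}, in Thin groups and superstrong approximation, MSRI Publ. \textbf{61}, Cambridge Univ. Press, 2014, 343--362.

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[SV05]{SV05} R. Sharma and T. N. Venkataramana, \emph{Generations for arithmetic groups}, Geom. Dedicata \textbf{114} (2005), 103--146.

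\bibitem[Vas72]{Vas72} L. N. Vaserstein, \emph{On the group \(\SL_{2}\) over Dedekind rings of arithmetic type}, Mat. Sb. \textbf{89} (1972), 313--322.

\bibitem[Ven14]{Ven14} T. N. Venkataramana, \emph{Monodromy of cyclic coverings of the projective line}, Invent. Math. \textbf{197} (2014), 1--45.

\bibitem[Vin71]{Vin71} E. B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 45--55.

\end{thebibliography}

\end{document}
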